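\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}

\title{Quantization of the Wess--Zumino--Witten and Hitchin equations over a compact base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip=6pt
\maketitle

\begin{abstract}
We show that if a compact polarized fibration carries a smooth solution of the Wess--Zumino--Witten (WZW) equation with irreducible Hamiltonian holonomy, then the direct images of all high powers of the polarization are slope stable. Their Hermitian--Yang--Mills metrics converge to the solution, with a complete asymptotic expansion. We also find the limit of the Hitchin equation in the space of K\"ahler potentials and prove the same theorem for it.

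Such solutions persist under small deformations of the data. We construct them near every Zariski dense non-unitary surface group representation in $SL(r,\mathbb C)$. For Kodaira fibrations pulled back to their Jacobians, we prove that their existence is equivalent to a stability property of the direct images, and to a numerical condition.
\end{abstract}

\section{Introduction}

Let $(B,\omega)$ be a compact connected K\"ahler manifold of dimension $m$, and let $\pi:X\to B$ be a proper holomorphic submersion with connected fibers $X_b$ of dimension $n\geq1$. Fix a relatively ample line bundle $L$ on $X$. We denote by $\mathcal H$ the space of weights $\phi$ of smooth metrics $e^{-\phi}$ on $L$ whose curvature $\alpha=i\partial\bar\partial\phi$ is positive on the fibers. Thus $\phi$ is a family of K\"ahler potentials parametrized by $B$.

We use local coordinates $z_j$ on $B$, with $\omega=i\sum dz_j\wedge d\bar z_j$ at the point in question, and $x_\lambda$ along the fibers. Repeated fiber indices are summed. The Wess--Zumino--Witten (WZW) equation is
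\begin{equation}\label{wzw}
W(\phi):=\sum_{j=1}^m\big(\phi_{j\bar j}-\phi_{j\bar\mu}\phi^{\bar\mu\lambda}\phi_{\lambda\bar j}\big)
=\frac{m\,\alpha^{n+1}\wedge\omega^{m-1}}{(n+1)\,\alpha^n\wedge\omega^m}=c,
\end{equation}
where the constant $c$ is determined by cohomology; see \cite{Don99,FLW,Wu23}. Its finite dimensional counterpart is the Hermitian--Yang--Mills (HYM) equation on the vector bundles $E_k=\pi_*L^k$, $k\gg0$.

For a trivial fibration over a bounded domain, Wu \cite{Wu23,Wu24} proved that the solutions of the HYM Dirichlet problems converge to the weak solution of the WZW equation. That theory rests on the maximum principle. Over a compact base, $E_k$ need not carry an HYM metric at all. Finski \cite{Fin1,Fin2} related approximate solutions of (\ref{wzw}) to the semistability of $E_k$ up to an error $o(k)$ in the slopes. He also suggested \cite[remark after Theorem 1.1]{Fin1} that exact solutions should correspond to HYM metrics on $E_k$, in the way that metrics of constant scalar curvature correspond to balanced metrics in Donaldson's theorem \cite{Don01}. A second question, raised in \cite[Section 1.1]{Wu24}, is what the Hitchin equation on $E_k$ becomes as $k\to\infty$. We treat the two questions together.

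By a \emph{Higgs field} on $(X,L)$ we mean a sequence $\theta=(\theta_k)$ of holomorphic $1$-forms on $B$, with values in fiberwise differential operators on $L^k$, such that $\theta_k\wedge\theta_k=0$ and locally
\begin{equation}\label{higgs}
\theta_k=k\sum_j\sum_{|I|\leq d}a_{j,I}(z,x,k^{-1})\,(k^{-1}\partial_x)^I\,dz_j .
\end{equation}
Here the order $d$ is arbitrary, and the $a_{j,I}$ are holomorphic in $(z,x)$ and polynomial in $k^{-1}$. Then $(E_k,\theta_k)$ is a Higgs bundle. The Hitchin equation for a Hermitian metric $H$ on it is
\begin{equation}\label{hitchin}
K(H):=i\Lambda_\omega\big(R^H+[\theta_k,\theta_k^*]\big)=\mu(E_k)\,\mathrm{Id},
\end{equation}
where $\mu(\mathcal F)=2\pi m\int c_1(\mathcal F)\wedge\omega^{m-1}/(\rk\mathcal F\int\omega^m)$ is the slope. For $\phi\in\mathcal H$ we evaluate the symbol of $\theta$ on the graph of $\partial_x\phi$:
$$f=\sum_jf_j\,dz_j,\qquad f_j=\sum_Ia_{j,I}(z,x,0)\,(\partial_x\phi)^I .$$
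This is a globally defined form on $X$. The limit of (\ref{hitchin}) turns out to be
\begin{equation}\label{main eq}
\M(\phi):=W(\phi)-i\sum_{j=1}^m\{f_j,\bar f_j\}=c,
\end{equation}
where $\{g,h\}=i\phi^{\bar\mu\lambda}(g_{\bar\mu}h_\lambda-g_\lambda h_{\bar\mu})$ is the Poisson bracket of the fibers. For $\theta=0$, equations (\ref{hitchin}) and (\ref{main eq}) are the HYM and WZW equations.

A product fibration solves (\ref{wzw}) and has trivial direct images, so stability of $E_k$ requires some irreducibility. For a real vector field $\xi$ on $B$, let $\xi^H$ be the lift to $X$ which is $\alpha$-orthogonal to the fibers. These lifts define a Hamiltonian connection, with curvature $F(\xi,\xi')=\alpha(\xi^H,\xi'^H)$.

\begin{definition}\label{irr}
Let $\mathfrak h\subset C^\infty(X,\mathbb R)$ be the smallest vector space that contains all $F(\xi,\xi')$ and $\re f(\xi)$ and is preserved by all the operators $\xi^H$ and $\{\re f(\xi),\cdot\}$. We say that $\phi$ is \emph{irreducible at} $b\in B$ if the functions in $\mathfrak h$ separate the points and the tangent vectors of $X_b$. It is \emph{irreducible} if this holds for every $b$.
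\end{definition}

In other words, the moment map of the infinitesimal holonomy embeds the fiber. To measure stability, put
$$\gap(E_k,\theta_k)=\inf_{\mathcal F}\big(\mu(E_k/\mathcal F)-\mu(\mathcal F)\big),$$
where $\mathcal F$ runs over the saturated $\theta_k$-invariant subsheaves with $0<\rk\mathcal F<\rk E_k$. If the gap is positive, then $(E_k,\theta_k)$ is stable, and (\ref{hitchin}) has a solution, unique up to scale \cite{UY,Sim}. For a metric $H$ on $E_k$, the Fubini--Study weight is $FS_k(H)=k^{-1}\log\sum_i|s_i|^2$, where $(s_i)$ is an orthonormal frame.

\begin{theorem}\label{main}
Let $\phi\in\mathcal H$ solve (\ref{main eq}).
\begin{enumerate}
\item[(a)] If $\phi$ is irreducible at one point of $B$, then $\gap(E_k,\theta_k)\to\infty$. In particular, for all large $k$, the Higgs bundle $(E_k,\theta_k)$ is stable and (\ref{hitchin}) has a solution $H_k$.
\item[(b)] If $\phi$ is irreducible, then there are $\phi_1,\phi_2,\ldots\in C^\infty(X)$ such that, for suitably scaled $H_k$ and every $J$,
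$$FS_k(H_k)=\phi+k^{-1}\phi_1+\dots+k^{-J}\phi_J+O(k^{-J-1})$$
uniformly on $X$, together with all derivatives along the fibers.
\end{enumerate}
\end{theorem}

As in \cite{Don01}, it follows that an irreducible solution is unique up to an additive constant.

The main point of the proof is a compactness theorem, Proposition \ref{compact}: endomorphisms of $E_k$ with bounded energy converge, as $k\to\infty$, to functions on $X$ without loss of $L^2$ mass. When $\theta=0$, the energy contains only derivatives along $B$. Control along the fibers comes from their commutators, as in H\"ormander's theorem \cite{Hor}. We adapt Kohn's proof \cite{Kohn} of that theorem to get an estimate that is uniform in $k$, and we combine it with Skoda's division theorem. The curvature expansion of Ma and Zhang \cite{MZ} is used throughout. The plan of correcting a formal solution by means of a spectral gap is Donaldson's \cite{Don01}.

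\subsection{Existence of solutions}

Theorem \ref{main} starts from a smooth solution, and we do not claim that one exists on every stable fibration. Already the geodesic equation in the space of K\"ahler potentials may fail to have smooth solutions \cite{LV}. That equation belongs to the case $m=1$, $\theta=0$, where $F$ is constant on the fibers and no solution is irreducible. At an irreducible solution the linearized equation is subelliptic, and smooth solvability becomes an open condition.

\begin{theorem}\label{open}
Suppose that the K\"ahler form $\omega$, the Higgs field $\theta$ and the complex structures of $L\to X\to B$ depend smoothly on a real parameter $t$. If (\ref{main eq}) has an irreducible solution for $t=0$, then it has one for every small $t$.
\end{theorem}

For instance, let $(V,\vartheta)$ be a Higgs bundle on a compact Riemann surface $B$. Take $X=\mathbb P(V^*)$ and $L=\mathcal O(1)$, so that $E_k=\Sym^kV$. The Lie algebra $\End V$ acts on $\Sym^kV$, and hence so does its tensor algebra. We denote this action by $q\mapsto q^{(k)}$.

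\begin{corollary}\label{higgs cor}
Suppose that $(V,\vartheta)$ corresponds to a Zariski dense representation of $\pi_1(B)$ in $SL(r,\mathbb C)$, and that $\vartheta\neq0$. Given $q_l\in H^0(B,K_B\otimes(\End V)^{\otimes l})$ for $1\leq l\leq d$, put
$$\theta_k=\vartheta^{(k)}+t\sum_lk^{1-l}q_l^{(k)}.$$
Then (\ref{main eq}) has an irreducible solution for small $t$, and the solutions of the Hitchin equations on $(\Sym^kV,\theta_k)$ converge to it as in Theorem \ref{main}.
\end{corollary}

For $r=2$, (\ref{main eq}) is a form of Hitchin's equation with gauge group $\mathrm{SDiff}(S^2)$ \cite{Hit}. Biquard \cite{Biq} solved that equation near the Fuchsian solution, by a different method. Higgs fields given by vector fields on K\"ahler fibers, which correspond to $d=1$, are studied by Li and Sheng \cite{LS}.

Our last result is not perturbative, and it includes fibrations which are not isotrivial. Let $Y\to M$ be a smooth family of curves of genus at least $2$ over a compact Riemann surface, with a section, and let $B\to M$ be its Jacobian fibration. We equip $B$ with $\omega=\omega_J+\omega_M$, where $\omega_J$ is the Betti form of the principal polarization and $\omega_M$ is any K\"ahler form on $M$. Let $X=Y\times_MB$ and $L=N\otimes\mathcal P$, where $N$ is relatively ample on $Y$ and $\mathcal P$ is the Poincar\'e bundle.

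\begin{theorem}\label{jac}
For this fibration, with $\theta=0$, the following are equivalent.
\begin{enumerate}
\item The WZW equation has an irreducible solution.
\item $\gap(E_k)\to\infty$.
\item The class $2\pi c_1(N)-c[\omega_M]$ has positive degree on every curve in $Y$.
\end{enumerate}
These conditions hold whenever $\omega_M$ has sufficiently large area.
\end{theorem}

The solution comes from Yau's theorem on the surface $Y$, so here a solution of the Calabi--Yau equation is a limit of HYM metrics. The bundles $E_k$ are pullbacks of relative Picard bundles. Stability of the Picard bundles of a single curve is due to Kempf \cite{Kem} and Ein--Lazarsfeld \cite{EL}.

The paper is arranged as follows. Section \ref{sec lemmas} contains five lemmas. In Section \ref{sec main} we prove the compactness theorem and deduce Theorem \ref{main}. Theorem \ref{open} and Corollary \ref{higgs cor} are proved in Section \ref{sec open}, and Theorem \ref{jac} in Section \ref{sec jac}.

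\section{Lemmas}\label{sec lemmas}

We first state the known asymptotics that we need. Fix a smooth volume form $d\nu$ along the fibers. For $\phi\in\mathcal H$, let $\Hilb_k(\phi)$ be the metric $\int_{X_b}|s|^2e^{-k\phi}d\nu$ on $E_k$. Write $\nabla$ and $R$ for its Chern connection and curvature, $\Pi_k$ for the fiberwise Bergman projection, and $\rho_k$ for the Bergman density. For $g\in C^\infty(X)$, let $T_g=\Pi_kg$ be the Toeplitz operator on $E_k$.

By \cite[Theorems 4.1.1 and 7.4.1]{MM} and the family results of \cite{MZ}, in particular \cite[Theorem 0.4]{MZ}, there are complete expansions with smooth coefficients
\begin{align}
\rho_k&\sim k^n\sum_{l\geq0}k^{-l}\rho^{(l)},\qquad \rho^{(0)}d\nu=\frac{\alpha^n}{(2\pi)^nn!},\label{berg}\\
T_gT_h&\sim T_{gh}+\sum_{l\geq1}k^{-l}T_{C_l(g,h)},\qquad ik[T_g,T_h]=T_{\{g,h\}}+O(k^{-1}),\label{prod}\\
iR(\xi,\xi')&\sim kT_{F(\xi,\xi')}+\sum_{l\geq0}k^{-l}T_{F_l(\xi,\xi')}.\label{curv}
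\end{align}
The first holds in $C^\infty(X)$, and the others hold in operator norm, uniformly on $B$. By H\"ormander's $L^2$ estimate we also have
\begin{equation}\label{hankel}
\|(1-\Pi_k)(gv)\|\leq Ck^{-1/2}\sup|dg|\,\|v\|,\qquad v\in E_{k,b}.
\end{equation}

The expansions are uniform for the weights $\phi+\sum_{l=1}^Jt_lu_l$ with fixed $u_l$ and small $t_l$, and their coefficients are smooth in the $t_l$. To see this, apply them over $B\times(\mathbb P^1)^J$ to $\phi+\sum t(w_l)u_l$, where $t$ is a small smooth function on $\mathbb P^1$ equal to $2\re w$ near $w=0$.

We write $v_j=\partial_{z_j}-\phi_{j\bar\mu}\phi^{\bar\mu\lambda}\partial_{x_\lambda}$ for the horizontal lift of $\partial_{z_j}$.

\begin{lemma}\label{expand}
We have $\nabla_\xi T_h=T_{\xi^Hh}+O(k^{-1})$. Moreover, $\theta_k-kT_f$ is a finite sum $\sum_{l\geq0}k^{-l}T_{f^{(l)}}$, and
\begin{equation}\label{Kexp}
K(\Hilb_k(\phi))\sim k\sum_{l\geq0}k^{-l}T_{\M_l(\phi)},\qquad\M_0=\M .
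\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be real and consider $\phi+2(\re w)h$ as above. Then $\nabla_w=\partial_w-kT_h$, so $R(\partial_w,\partial_{\bar z_j})=k\nabla_{\bar j}T_h$. At $w=0$ we have $F(\partial_w,\partial_{\bar z_j})=i\bar v_jh$. Hence (\ref{curv}) gives $\nabla_{\bar j}T_h=T_{\bar v_jh}+O(k^{-1})$. The formula for $\nabla_j$ is the adjoint of this one.

In (\ref{higgs}), substitute $k^{-1}\partial_\lambda=k^{-1}\nabla^{L^k}_\lambda+\phi_\lambda$ and expand. For a compactly supported coefficient $a$ and any smooth section $s$, integration by parts against holomorphic sections gives $\Pi_k(a\nabla^{L^k}_\lambda s)=\Pi_k(a's)$, with $a'$ independent of $k$. After a partition of unity this removes all derivatives, and it gives the assertion about $\theta_k$. Now (\ref{Kexp}) follows from (\ref{prod}) and (\ref{curv}).
\end{proof}

Next we linearize $\M$. Let $dV$ be the probability measure on $X$ proportional to $\alpha^n\wedge\omega^m$. For real $u$, let $Y_u=\frac12\phi^{\bar\mu\lambda}(u_{\bar\mu}\partial_\lambda+u_\lambda\partial_{\bar\mu})$. Define a symmetric operator $\LL$ on real functions by
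\begin{equation}\label{L}
\int_Xw\,\LL u\,dV=-\re\int_X\sum_j\big(v_jw\,\overline{v_ju}+\{f_j,w\}\overline{\{f_j,u\}}\big)dV .
\end{equation}

\begin{lemma}\label{linear}
The derivative of $\M$ at $\phi$ in the direction $u$ is $\LL u+Y_u\M(\phi)$.
\end{lemma}

\begin{proof}
Write $\delta$ for this derivative. From (\ref{wzw}), $\delta W=\sum_j\partial\bar\partial u(v_j,\bar v_j)$. Stokes' theorem, applied to $w\,i\partial\bar\partial u\wedge\alpha^n\wedge\omega^{m-1}$, gives
$$\int w\big(\delta W+W\phi^{\bar\mu\lambda}u_{\lambda\bar\mu}\big)dV=-\int\Big(\re\sum_jv_jw\,\overline{v_ju}+W\,Y_uw\Big)dV .$$
Integrating the second term on the left by parts along the fibers, we see that $\delta W-Y_uW$ is the operator defined by the first term in (\ref{L}).

On a fiber, the Lie derivative of $\alpha$ along $Y_u$ is $i\partial\bar\partial u=\delta\alpha$. Therefore $\delta-Y_u$ obeys the Leibniz rule for the Poisson bracket. Since $f_j$ is a holomorphic function of $x$ and $\partial_x\phi$, we have $\delta f_j=\phi^{\bar\mu\lambda}(f_j)_{\bar\mu}u_\lambda$, and so $(\delta-Y_u)f_j=-\frac i2\{f_j,u\}$. It follows that
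$$(\delta-Y_u)\big(-i\{f_j,\bar f_j\}\big)=\tfrac12\big(\{\bar f_j,\{f_j,u\}\}+\{f_j,\{\bar f_j,u\}\}\big),$$
which is the operator defined by the second term in (\ref{L}).
\end{proof}

The third lemma is a version of Kohn's argument. It does not refer to an underlying manifold, so it applies to matrices as well as to functions.

\begin{lemma}\label{kohn}
Let $Z_1,\dots,Z_p$ be skew-symmetric operators on a real inner product space, and let $q\leq p$. Suppose that $1-\tau^{-2}\sum_aZ_a^2$ has an inverse $S_\tau$ for every $\tau\geq1$. Put
$$\|A\|_Z^2=\|A\|^2+\sum_{a\leq p}\|Z_aA\|^2,\qquad\mathcal E(A)=\|A\|^2+\sum_{i\leq q}\|Z_iA\|^2 .$$
Assume that
\begin{enumerate}
\item[(i)] $\|[Z_a,Z_b]A\|\leq C_0\|A\|_Z$ for all $a$ and $b$;
\item[(ii)] for every $a>q$ there are $i\leq q$ and $b<a$ with $\|Z_a-[Z_i,Z_b]\|\leq C_0$.
\end{enumerate}
Then, with $\epsilon=2^{-p}$ and $C$ depending only on $p$ and $C_0$,
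\begin{equation}\label{subell}
\|S_\tau A\|_Z\leq\tau\|A\|,\qquad\|A-S_\tau A\|^2\leq\|A\|^2-\langle A,S_\tau A\rangle\leq C\tau^{-2\epsilon}\mathcal E(A).
\end{equation}
\end{lemma}

\begin{proof}
Write $S=S_\tau$ and introduce the mutually dual norms
$$\|A\|_+^2=\|A\|^2+\tau^{-2}\sum_a\|Z_aA\|^2,\qquad\|A\|_-^2=\langle A,SA\rangle=\|SA\|_+^2 .$$
We have $\|A\|_-\leq\|A\|\leq\|A\|_+$ and $\|A\|_Z\leq\tau\|A\|_+$. This gives everything in (\ref{subell}) except the last inequality.

If $Z$ is one of the $Z_a$ or $[Z_a,Z_b]$, then $\|ZA\|\leq C\tau\|A\|_+$, and by duality $\|ZA\|_-\leq C\tau\|A\|$. The identity
$$[Z_b,S]=\tau^{-2}\sum_aS\big([Z_b,Z_a]Z_a+Z_a[Z_b,Z_a]\big)S$$
then shows that $\|[Z_b,S]A\|_+\leq C\|A\|_-$. Consequently, for $G=SZ_a$, the three operators
$$G,\qquad G^*=-G-[Z_a,S],\qquad[Z_b,G]=[Z_b,S]Z_a+S[Z_b,Z_a]$$
have norm at most $C\tau$ from $\|\cdot\|$ to $\|\cdot\|_+$.

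Normalize $\mathcal E(A)=1$ and set $m_a=\|Z_aA\|_-$. Then $m_a\leq1$ for $a\leq q$. For $a>q$, with $i$ and $b$ as in (ii),
\begin{align*}
m_a^2=\langle Z_aA,GA\rangle&=-\langle Z_bA,Z_iGA\rangle+\langle Z_iA,Z_bGA\rangle+O(\tau)\\
&=\big\langle Z_bA,(G^*-G)Z_iA-[Z_i,G]A\big\rangle+\langle Z_iA,[Z_b,G]A\rangle+O(\tau)\\
&\leq C\tau(1+m_b).
\end{align*}
By induction $m_a\leq C\tau^{1-\epsilon}$ for all $a$. Hence $\|Z_aSA\|\leq m_a+C\leq C\tau^{1-\epsilon}$. The resolvent identity now gives
$$\langle A,S_{2\tau}A\rangle-\langle A,S_\tau A\rangle=\tfrac34\tau^{-2}\sum_a\langle Z_aS_\tau A,Z_aS_{2\tau}A\rangle\leq C\tau^{-2\epsilon}.$$
Since $\|A\|^2\leq\|A\|_-\|A\|_+$, we have $\langle A,S_\tau A\rangle\to\|A\|^2$ as $\tau\to\infty$. Summing over $\tau,2\tau,4\tau,\dots$ finishes the proof.
\end{proof}

The last two lemmas concern a single fiber, with constants uniform in $b\in B$, in $x\in X_b$ and in large $k$. Fix $r$ so large that $L^r$ is very ample on the fibers and $E_{r,b}=H^0(X_b,L^r)$. Pointwise norms of sections include the weight.

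For $s\in E_{r,b}$, let $M_s:E_{k-r,b}\to E_{k,b}$ be multiplication by $s$. Its adjoint is $M_s^*v=\Pi_{k-r}(\bar sv)$, where $\bar s$ is the dual section of $L^{-r}$. The estimate (\ref{hankel}) also holds with $\bar s$ in place of $g$. Applying it to both factors of $\langle M_s^*v,M_{s'}^*v'\rangle$, we get, for unit sections $s$ and $s'$,
\begin{equation}\label{MM}
M_{s'}M_s^*=T_{s'\bar s}+O(k^{-1}).
\end{equation}
Let $e_x\in E_{k,b}$ be a unit vector orthogonal to all sections vanishing at $x$, and let $P_x$ be the projection onto $\mathbb Ce_x$. Then $\int_{X_b}P_x\,\rho_kd\nu=\mathrm{Id}$, and $M_s^*e_x=0$ whenever $s(x)=0$.

\begin{lemma}\label{division}
If $s_1,\dots,s_l$ is an orthonormal basis of $\{s\in E_{r,b}:s(x)=0\}$, then
$$\|(1-P_x)v\|^2\leq Ck\sum_j\|M_{s_j}^*v\|^2\qquad\text{for all }v\in E_{k,b}.$$
\end{lemma}

\begin{proof}
It suffices to write every $w\in E_{k,b}$ with $w(x)=0$ as $\sum s_jw_j$, where $\sum\|w_j\|^2\leq Ck\|w\|^2$. Indeed, for $w=(1-P_x)v$ we then have $\|w\|^2=\sum\langle M_{s_j}^*v,w_j\rangle$. Let $\|w\|=1$. Cauchy's estimates on a ball of radius $k^{-1/2}$ give $|\nabla w(x)|\leq Ck^{(n+1)/2}$.

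We first remove the linear part of $w$. Let $e$ be the vector $e_x$ of level $k-r$. Then $|e(x)|^2=\rho_{k-r}(x)\geq k^n/C$. By (\ref{MM}),
$$\|s_je\|^2=\langle T_{|s_j|^2}e,e\rangle=\|M_{s_j}^*e\|^2+O(k^{-1})=O(k^{-1}).$$
The differentials of the $s_j$ span the cotangent space at $x$. So there are numbers $c_j=O(k^{1/2})$ such that $w'=w-\sum c_js_je$ vanishes to second order at $x$, and $\|w'\|\leq C$.

We divide $w'$ by means of Skoda's theorem \cite{Sko,Dem}, in the following form. Put $|s|^2=\sum|s_j|^2$, and let $G$ be a Hermitian line bundle on $X_b$ with curvature at least $(n+\frac12)r\alpha$. Then a holomorphic section $w'$ of $K_{X_b}\otimes G\otimes L^r$ can be written as $\sum s_jw'_j$ with
$$\int\sum_j|w_j'|^2|s|^{-2n-1}\leq(2n+1)\int|w'|^2|s|^{-2n-3},$$
provided that the right side is finite.

Take $G=L^{k-r}\otimes K_{X_b}^{-1}$ and multiply its metric by $(|s|^2+a/k)^{n+1/2}$. Since $i\partial\bar\partial\log(|s|^2+a/k)\leq(Ck/a)\alpha$, the curvature condition holds if $a$ is a large constant. In the original norms we obtain
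$$\sum_j\|w_j'\|^2\leq C\int|w'|^2|s|^{-2}\Big(1+\frac a{k|s|^2}\Big)^{n+1/2}d\nu .$$
The function $|s|$ is comparable to the distance $d_x$ from $x$. So the region $d_x\geq k^{-1/2}$ contributes at most $Ck$. On its complement $|w'|^2\leq Ck^{n+2}d_x^4$ by Cauchy's estimates, and the contribution is at most
$$Ck^{3/2}\int_{d_x<k^{-1/2}}d_x^{1-2n}d\nu\leq Ck.$$
Thus $w_j=w_j'+c_je$ has the required bound.
\end{proof}

For $A\in\End E_{k,b}$, we write $|A|$ for the Hilbert--Schmidt norm, $\sigma(A)(x)=\langle Ae_x,e_x\rangle$ for the Berezin symbol, and $D_gA=ik[T_g,A]$. Note that $\tr(AT_g)=\int\sigma(A)g\,\rho_kd\nu$, and that
\begin{equation}\label{var}
\mathrm{Var}(A):=\int_{X_b}\|(1-P_x)Ae_x\|^2\rho_kd\nu=|A|^2-\int_{X_b}|\sigma(A)|^2\rho_kd\nu .
\end{equation}
Lower bounds for this quantity are used in the theory of balanced metrics \cite{PS}. We need an upper bound.

\begin{lemma}\label{variance}
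Suppose that $h=(h_1,\dots,h_d):X\to\mathbb R^d$ embeds every fiber, and put $|A|_h^2=|A|^2+\sum_a|D_{h_a}A|^2$. Then $|D_gA|\leq C_g|A|_h$ for every $g\in C^\infty(X)$, and
$$\mathrm{Var}(A)\leq Ck^{-1}|A|_h^2 .$$
\end{lemma}

\begin{proof}
For $\zeta\in\mathbb R^d$ and $0\leq t\leq1$, let $g_t=e^{it\zeta\cdot h}$. By (\ref{hankel}),
$$\frac d{dt}T_{g_t}=iT_{\zeta\cdot h}T_{g_t}+O(|\zeta|^2/k),$$
so $T_{g_1}=\exp(iT_{\zeta\cdot h})+O(|\zeta|^2/k)$. Since $|[e^{iS},A]|\leq|[S,A]|$ for Hermitian $S$, we get $|D_{g_1}A|\leq C(1+|\zeta|^2)|A|_h$. Every smooth $g$ has the form $G(\pi(x),h(x))$ with $G\in C^\infty_c(B\times\mathbb R^d)$. Fourier inversion in the second variable proves the first assertion.

Let $(t_i)$ be a local orthonormal frame of $E_r$. As $\sum|t_i|^2$ is bounded below, $\|w\|^2\leq C\sum\|M_{t_i}w\|^2$. If $s$ is a unit section vanishing at $x$, then $M_s^*e_x=0$, and therefore
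$$\|M_s^*Ae_x\|^2\leq C\sum_i\|[M_{t_i}M_s^*,A]e_x\|^2\leq C\sum_{i,j}\|[M_{t_i}M_{t_j}^*,A]e_x\|^2 .$$
We apply Lemma \ref{division} to $v=Ae_x$ and integrate over $x$. This gives
$$\mathrm{Var}(A)\leq Ck\sum_{i,j}|[M_{t_i}M_{t_j}^*,A]|^2.$$
By (\ref{MM}) and the first assertion, each of these commutators has norm at most $Ck^{-1}|A|_h$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec main}

Fix $\phi\in\mathcal H$ and real functions $u_1,\dots,u_J$, where $J\geq0$, and put $\psi_k=\phi+\sum_{l=1}^Jk^{-l}u_l$. In this section $E_k$ carries the metric $\Hilb_k(\psi_k)$, while $\xi^H$, $F$, $f$, $dV$ and the Poisson bracket refer to $\phi$. Since $\psi_k-\phi=O(k^{-1})$, Lemmas \ref{division} and \ref{variance} remain valid, and so do the leading order formulas in (\ref{prod}), (\ref{curv}) and Lemma \ref{expand}.

Let $N_k=\rk E_k$. We write $\int_B$ for the average over $B$. For Hermitian sections $A,A'$ of $\End E_k$, put
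\begin{gather*}
\langle A,A'\rangle=\frac1{N_k}\int_B\tr AA',\\
|D''A|^2=\sum_j\big(|\nabla_{\bar j}A|^2+|[\theta_k(\partial_{z_j}),A]|^2\big),\qquad\|D''A\|^2=\frac1{N_k}\int_B|D''A|^2 .
\end{gather*}
By (\ref{berg}) and (\ref{var}), $\|\sigma(A)\|_{L^2(dV)}\leq(1+o(1))\|A\|$. By duality, $\|T_g\|\leq(1+o(1))\|g\|_{L^2(dV)}$.

We call the vector fields $\xi^H$ and $\{\re f(\xi),\cdot\}$ on $X$ the \emph{generators}. Since $d\alpha=0$, the flow of $\xi^H$ preserves the symplectic forms of the fibers, and
\begin{equation}\label{classical}
[\xi^H,\xi'^H]=[\xi,\xi']^H-\{F(\xi,\xi'),\cdot\}.
\end{equation}
So the Lie algebra which they generate contains $\{h,\cdot\}$ for all $h\in\mathfrak h$. Let $U\subset B$ be the open set where $\phi$ is irreducible. Over $U$ this Lie algebra spans $TX$, and a distribution annihilated by the generators is locally constant there.

\begin{proposition}\label{compact}
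Let $A_k$ be Hermitian $W^{1,2}$ sections of $\End E_k$, for some sequence $k\to\infty$, supported in a fixed compact subset of $U$. Suppose that $\|A_k\|+\|D''A_k\|$ is bounded. Then, along a subsequence, $\sigma(A_k)$ converges in $L^2(X)$ to a function $a$, and $\|A_k\|\to\|a\|$. For every generator $Z$,
\begin{equation}\label{lsc}
\|Za\|\leq C_Z\liminf\|D''A_k\| .
\end{equation}
\end{proposition}

\begin{proof}
By approximation we may assume that the $A_k$ are smooth and supported in a compact set $U_0\subset U$. The operators $\hat\xi=\nabla_\xi+\frac12\dv\xi$ and $D_h$, for real $h$, are skew-symmetric on Hermitian sections. By (\ref{prod}), (\ref{curv}) and Lemma \ref{expand}, they satisfy
\begin{equation}\label{relations}
[\hat\xi,\hat\xi']\equiv\widehat{[\xi,\xi']}-D_{F(\xi,\xi')},\qquad[\hat\xi,D_h]\equiv D_{\xi^Hh},\qquad[D_g,D_h]\equiv D_{\{g,h\}}
\end{equation}
modulo operators that are bounded uniformly in $k$.

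By compactness, finitely many functions in $\mathfrak h$ embed all the fibers over a neighborhood of $U_0$. Add finitely many functions $h'$ which vanish over $U_0$, so that the whole collection $h$ embeds every fiber of $\pi$.

Let $Z_1,\dots,Z_q$ consist of the operators $D_{h'}$, and of $\hat\xi$ and $D_{\re f(\xi)}$ for $\xi$ in a finite set of vector fields that spans $TB$. Extend this list to $Z_1,\dots,Z_p$ by successive brackets with $Z_1,\dots,Z_q$, replacing each bracket by the corresponding right side in (\ref{relations}). By the definition of $\mathfrak h$, we can make these choices, independently of $k$, so that every $D_{h_a}$ is a linear combination of $Z_1,\dots,Z_p$. Then
\begin{equation}\label{Znorm}
\frac1{N_k}\int_B\big(|\nabla A|^2+|A|_h^2\big)\leq C\|A\|_Z^2 .
\end{equation}

We check the hypotheses of Lemma \ref{kohn}. Condition (ii) holds by construction. Condition (i) follows from (\ref{relations}), (\ref{Znorm}) and Lemma \ref{variance}. The inverse $S_\tau$ exists because $\sum Z_a^2$ is elliptic on $B$ and nonpositive. All constants are independent of $k$.

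We have $D_{h'}A_k=0$ and $\theta_k=kT_f+O(1)$. As $A_k$ is Hermitian, $D''A_k$ also controls $\nabla_jA_k$ and $[\theta_k^*,A_k]$. Hence $\mathcal E(A_k)$ is bounded, and $A_k'=S_\tau A_k$ satisfies
\begin{equation}\label{smoothing}
\|A_k-A_k'\|\leq C\tau^{-\epsilon},\qquad\|A_k'\|_Z\leq C\tau .
\end{equation}

Regard $P_x$ as a section of $\pi^*\End E_k$ over $X$. Its covariant derivative is given by the second fundamental form of the quotient $\pi^*E_k\to L^k$. The curvature of $E_k$ is $O(k)$, and so is the curvature $i\partial\bar\partial(k\psi_k+\log\rho_k)$ of the quotient metric. The Gauss--Codazzi formula therefore gives $|\nabla P_x|^2\leq Ck$. Since $\sigma(A)=\tr(AP_x)$ and $\nabla P_x$ is off-diagonal with respect to $P_x$,
$$|d\sigma(A'_k)|\leq|\sigma(\nabla A_k')|+Ck^{1/2}\|(1-P_x)A_k'e_x\| .$$
Together with Lemma \ref{variance}, (\ref{var}) and (\ref{Znorm}), this shows that for fixed $\tau$
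$$\|\sigma(A_k')\|_{W^{1,2}(X)}\leq C\tau,\qquad\|A_k'\|-\|\sigma(A_k')\|\to0 .$$
In view of (\ref{smoothing}) and Rellich's theorem, the sequence $\sigma(A_k)$ is precompact in $L^2$, and $\|A_k\|-\|\sigma(A_k)\|\to0$.

Finally, let $g$ be a real test function, and put $\Theta=\frac12(\theta_k(\xi)+\theta_k(\xi)^*)$. By Lemma \ref{expand} and (\ref{prod}),
\begin{align*}
\langle\nabla_\xi A_k,T_g\rangle&\to-\int a\,(\xi^Hg+g\dv\xi)\,dV,\\
\langle i[\Theta,A_k],T_g\rangle&\to-\int a\,\{\re f(\xi),g\}\,dV .
\end{align*}
The left sides are bounded by $C_\xi\|D''A_k\|\,\|g\|_{L^2}$. This proves (\ref{lsc}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Take $J=0$. By (\ref{Kexp}), $K(\Hilb_k(\phi))=ck\,\mathrm{Id}+O(1)$. Suppose that, for infinitely many $k$, there are proper saturated invariant subsheaves $\mathcal F_k\neq0$ with $\mu(E_k/\mathcal F_k)-\mu(\mathcal F_k)\leq C$.

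Let $Q_k$ be the orthogonal projection onto $\mathcal F_k$, and let $\beta_k=\rk\mathcal F_k/N_k$. The section $Q_k$ is in $W^{1,2}$, and the Chern--Weil formula \cite[Lemma 3.2]{Sim} says that
$$\rk\mathcal F_k\cdot\mu(\mathcal F_k)=\int_B\big(\tr(Q_kK)-|D''Q_k|^2\big).$$
It follows that
$$\mu(E_k/\mathcal F_k)-\mu(\mathcal F_k)=\frac{\|D''Q_k\|^2}{\beta_k(1-\beta_k)}+O(1).$$
Replacing $Q_k$ by $1-Q_k$ if necessary, we obtain projections of rank $\beta_kN_k$ with $0<\beta_k\leq\frac12$ and $\|D''Q_k\|^2\leq C\beta_k$. We may assume that $\beta_k\to\beta$.

Choose $\chi\in C_c^\infty(U)$ with $\chi\geq0$ and $\chi=1$ on a ball $U'$. Apply Proposition \ref{compact} to $A_k=\beta_k^{-1/2}\chi Q_k$. The limit $a$ is nonnegative, $\|a\|=\|\chi\|$, and the average of $a$ over $X_b$ is $\beta^{1/2}\chi(b)$ for almost every $b$. In particular $\beta>0$.

The function $p=\beta^{1/2}a$ satisfies $0\leq p\leq\chi$ and
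$$\int p^2\,dV=\beta\|\chi\|^2=\int\chi p\,dV .$$
So $p^2=p$ over $U'$. For every generator $Z$ we have $Zp\in L^2$, and the chain rule gives $(2p-1)Zp=0$ over $U'$. Thus $Zp=0$ there, and $p$ is identically $0$ or identically $1$ on $\pi^{-1}(U')$. This is impossible, because its fiber averages equal $\beta\in(0,\frac12]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
We first solve the equation formally. Choose real vector fields $\xi_i$ on $B$ such that $\sum_i\zeta(\xi_i)^2=\sum_j|\zeta(\partial_{z_j})|^2$ for all real covectors $\zeta$. Then (\ref{L}) reads
\begin{equation}\label{squares}
\LL=-\sum_iX_i^*X_i,
\end{equation}
where the $X_i$ are the generators $\xi_i^H$ and $2\{\re f(\xi_i),\cdot\}$. They satisfy the bracket condition on all of $X$. By H\"ormander's theorem \cite{Hor}, $\LL$ is subelliptic. Its kernel consists of the constants, so every smooth function has the form $\LL u+\text{constant}$ with $u$ smooth.

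Expand $\sum_lk^{-l}\M_l(\psi_k)$ in powers of $k^{-1}$. By Lemma \ref{linear}, the coefficient of $k^{-l}$, for $1\leq l\leq J$, is $\LL u_l$ plus a smooth function determined by $u_1,\dots,u_{l-1}$. We choose the $u_l$ successively so that these coefficients are constant. For $H=\Hilb_k(\psi_k)$, formula (\ref{Kexp}) then gives
\begin{equation}\label{error}
\varepsilon_k:=\sup_B|K(H)-\mu(E_k)\mathrm{Id}|=O(k^{n/2-J}).
\end{equation}
We take $J>n/2$.

Next we claim that, for large $k$ and all Hermitian $A$,
\begin{equation}\label{spectral}
\|A\|\leq C\|D''A\|\qquad\text{whenever }\int_B\tr A=0 .
\end{equation}
Otherwise there are such sections $A_k$ with $\|A_k\|=1$ and $\|D''A_k\|\to0$. Proposition \ref{compact} produces a function of norm $1$ and mean $0$ which is annihilated by the generators. It would be constant, which is absurd.

By part (a), the solution $H_k$ exists. Write $H_k=He^s$, scaled so that $\int_B\tr s=0$, and put $S=\sup_B|s|$. Let $\Delta=i\Lambda_\omega\partial\bar\partial$. Differentiating $K(He^{ts})$ in $t$, as in \cite[Sections 3 and 5]{Sim}, gives the pointwise identity
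$$\tr\big(s(K(H_k)-K(H))\big)=-\tfrac12\Delta|s|^2+\int_0^1|D''s|^2_{He^{ts}}\,dt .$$
The integrand is at least $e^{-2tS}|D''s|_H^2$. Hence
\begin{equation}\label{pointwise}
-\tfrac12\Delta|s|^2+\frac{|D''s|^2}{1+2S}\leq\varepsilon_k|s| .
\end{equation}
Integrating this and using (\ref{spectral}), we get $\int_B|s|^2\leq C\varepsilon_k^2(1+S)^2$. By (\ref{pointwise}) we also have $\Delta|s|^2\geq-2\varepsilon_kS$. Green's formula on $B$ therefore yields
$$S^2\leq\int_B|s|^2+C\varepsilon_kS\leq C\varepsilon_k^2(1+S)^2+C\varepsilon_kS .$$
Since $\varepsilon_k\to0$, it follows that $S\leq C\varepsilon_k$ for large $k$.

It remains to note that
$$FS_k(H_k)=\psi_k+k^{-1}\log\rho_k+k^{-1}\log\sigma(e^{-s}).$$
The last term is $O(\varepsilon_k)$. Each derivative along the fibers costs at most a fixed power of $k$, by Cauchy's estimates for the holomorphic kernel of $e^{-s}-\mathrm{Id}$. Now rescale $H_k$ so that $FS_k(H_k)-\phi$ has mean zero, which removes the constant $nk^{-1}\log k$. Since $J$ is arbitrary, (\ref{berg}) and (\ref{error}) give the expansion.
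\end{proof}

\section{Proof of Theorem \ref{open}}\label{sec open}

Let $\phi$ be the given solution at $t=0$. We restrict $(t,u)$ to a small neighborhood of $(0,0)$ in $\mathbb R\times C^\infty(X)$. Let $\LL$ be the operator (\ref{squares}) attached to the data at time $t$ and the weight $\phi+u$, with the $\xi_i$ chosen smoothly in $t$. Irreducibility is an open condition, because it is witnessed by finitely many functions which embed the fibers. We write $\|\cdot\|_l$ for the Sobolev norms on $X$, and $C_0^\infty(X)$ for the functions of mean zero with respect to a fixed volume form.

\begin{lemma}\label{tame}
There is an integer $l_0$ such that, for all $l\geq0$ and $w\in C_0^\infty(X)$,
$$\|w\|_l\leq C_l\big(\|\LL w\|_l+\|u\|_{l+l_0}\|\LL w\|_0\big).$$
\end{lemma}

\begin{proof}
By (\ref{classical}), the operators $\xi^H+\frac12\dv\xi$ and $\{h,\cdot\}$ satisfy the same relations as in (\ref{relations}). We form a list $Z_a$ from them as in the proof of Proposition \ref{compact}, now without any functions $h'$. The resulting vector fields span $TX$, so $\|\cdot\|_Z$ is equivalent to $\|\cdot\|_1$, and Lemma \ref{kohn} applies uniformly in $(t,u)$. Since $\langle w,S_\tau w\rangle\leq C\tau\|w\|_{-1}\|w\|_0$, it gives, for every $\delta>0$ and every smooth $w$,
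\begin{equation}\label{compact est}
\|w\|_0\leq\delta\sum_i\|X_iw\|_0+C_\delta\|w\|_{-1}.
\end{equation}

After shrinking the neighborhood, we have $\|w\|_0\leq C\sum\|X_iw\|_0$ on $C_0^\infty(X)$. Otherwise there would be unit vectors $w$ with $X_iw\to0$ along a sequence $(t,u)\to(0,0)$. Their weak limits would be constant, hence zero. Then $\|w\|_{-1}\to0$, contrary to (\ref{compact est}). By (\ref{squares}), this proves the case $l=0$.

Let $D$ be a product of $l$ vector fields taken from a fixed finite set that spans $TX$. Write $\LL=\sum(X_i^2+c_iX_i)$. Then
$$[D,\LL]=\sum_i\big(2X_i[D,X_i]+[[D,X_i],X_i]+[D,c_iX_i]\big).$$
The operators $[D,X_i]$, $[[D,X_i],X_i]$ and $[D,c_iX_i]$ have order at most $l$. By the Leibniz rule and the usual interpolation inequalities, each of them maps $w$ to a function of norm at most $C_l(\|w\|_l+\|u\|_{l+l_0}\|w\|_0)$, with $l_0$ independent of $l$. We insert this into $\sum\|X_iDw\|^2=-\langle\LL Dw,Dw\rangle$ and integrate the outer $X_i$ by parts. The result is
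$$\sum_i\|X_iDw\|_0\leq C_l\big(\|\LL w\|_l+\|w\|_l+\|u\|_{l+l_0}\|w\|_0\big).$$
Apply (\ref{compact est}) to $Dw$, sum over $D$, and take $\delta$ small enough to absorb $\|w\|_l$. The remaining term $C_\delta\|w\|_{l-1}$ is handled by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
We use the Nash--Moser theorem with quadratic error \cite[Part III, Theorem 3.3.1]{Ham}. It concerns a smooth tame map $\mathcal A(t,y)$ that vanishes at $(0,y_0)$. If $D_y\mathcal A$ has a smooth tame right inverse, up to an error which is smooth tame and bilinear in $\mathcal A(t,y)$ and the argument, then $\mathcal A(t,y)=0$ can be solved near $y_0$ for all small $t$.

Take $\mathcal A(t,u,c)=\M_t(\phi+u)-c$, with $y=(u,c)\in C_0^\infty(X)\times\mathbb R$. By Lemma \ref{linear},
$$D_y\mathcal A\,(w,c')=\LL w-c'+Y_w\mathcal A .$$
The map $(w,c')\mapsto\LL w-c'$ is bijective onto $C^\infty(X)$ by H\"ormander's theorem. Its inverse is tame by Lemma \ref{tame}, and it is continuous in $(t,u)$ by the same lemma and the resolvent identity. Hence it is smooth tame \cite[Part II, Theorem 3.1.1]{Ham}. The term $Y_w\mathcal A$ is an error of the permitted kind. The solutions obtained are close to $\phi$, so they are irreducible.
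\end{proof}

\begin{proof}[Proof of Corollary \ref{higgs cor}]
For $A\in\End V$, the operator $k^{-1}A^{(k)}$ is locally of the form $a_0+\sum a_\lambda k^{-1}\partial_\lambda$, with holomorphic coefficients independent of $k$. So $\theta$ is a Higgs field in the sense of (\ref{higgs}). By Theorems \ref{open} and \ref{main}, it suffices to find an irreducible solution for $t=0$.

Let $\phi$ be the Fubini--Study weight of the harmonic metric on $V$, and let $d\nu$ be the Fubini--Study volume. Then $\Hilb_k(\phi)$ is a constant multiple of the induced metric on $\Sym^kV$, which solves (\ref{hitchin}). Hence $\M(\phi)=0$ by (\ref{Kexp}).

The space $\mathfrak h$ consists of the Hamiltonians of certain sections of $\mathfrak{su}(V)$. These are obtained from the curvature and from $\vartheta(\xi)-\vartheta(\xi)^*$ by taking covariant derivatives and brackets with the latter. Let $\mathfrak k_b$ be the span of their values at $b$. The harmonic metric is real analytic. So a covector which annihilates $\mathfrak k_b$ still annihilates $\mathfrak k$ after parallel transport along an analytic arc, and $\mathfrak k$ is a parallel subbundle.

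Its complexification is nonzero, and is preserved by $[\vartheta,\cdot]$ and $[\vartheta^*,\cdot]$. It is therefore preserved by the flat connection $\nabla+\vartheta+\vartheta^*$. By Zariski density it equals $\mathfrak{sl}(V)$. Thus $\mathfrak k=\mathfrak{su}(V)$, whose moment map embeds each projective space $X_b$.
\end{proof}

\section{Jacobian fibrations}\label{sec jac}

We return to the setting of Theorem \ref{jac}. Locally over $M$, the period lattice identifies $B$ with the product of $M$ and a real torus, in such a way that the constant sections are holomorphic. The Betti form $\omega_J$ is the constant form in these coordinates that represents the polarization. Likewise, the Poincar\'e bundle on $B\times_MB$ has a canonical metric whose curvature $\eta$ is constant in these coordinates and pairs the two torus factors.

The Abel--Jacobi map embeds $X=Y\times_MB$ in $B\times_MB$. Over a point of $M$ we can choose complex linear coordinates $y_j$ and $z_j$ on the two factors such that
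$$\omega_J=i\sum_jdz_j\wedge d\bar z_j,\qquad\eta=i\sum_j(dy_j\wedge d\bar z_j+dz_j\wedge d\bar y_j).$$
Let $\chi$ be the restriction of $i\sum dy_j\wedge d\bar y_j$ to the fibers of $Y$. Then $\chi\wedge\omega_M$ is a smooth positive volume form on $Y$.

\begin{proof}[Proof of Theorem \ref{jac}]
Let $\Omega\in2\pi c_1(N)$ be positive on the fibers of $Y$, and let $\phi\in\mathcal H$ have curvature $\alpha=\Omega+\eta$. On a fiber $\Sigma$ of $Y$, write $\Omega=ig\,dx\wedge d\bar x$ and $dy_j=\gamma_jdx$. Then
\begin{equation}\label{jac curv}
v_j=\partial_{z_j}-g^{-1}\bar\gamma_j\partial_x,\qquad F_{j\bar l}:=-iF(\partial_{z_j},\partial_{\bar z_l})=-g^{-1}\bar\gamma_j\gamma_l .
\end{equation}
The direction in $B$ orthogonal to the $\partial_{z_j}$ is that of the constant sections, and $\eta$ vanishes on their preimages in $X$. Adding the contribution of this direction, we get
$$W(\phi)=\frac{\Omega^2-2\chi\wedge\omega_M}{2\,\Omega\wedge\omega_M}.$$
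So, for weights of this type, the WZW equation is
\begin{equation}\label{CY}
(\Omega-c\,\omega_M)^2=2\chi\wedge\omega_M .
\end{equation}
Since $c$ is the average of $W(\phi)$, the class $\kappa=[\Omega]-c[\omega_M]$ always satisfies $\kappa^2=2\int\chi\wedge\omega_M>0$. The same identity shows that $c\int_M\omega_M\to-\infty$ as $\int_M\omega_M\to\infty$. Hence $\kappa$ is ample when the area is large.

Assume Statement 3. Then $\kappa$ is K\"ahler, by the Nakai--Moishezon criterion for real classes \cite{CP}, and Yau's theorem \cite{Yau} gives a smooth solution of (\ref{CY}). We check that it is irreducible.

Near a point of $\Sigma$ where $F_{j\bar j}\neq0$, the curve is a graph over the $y_j$-axis. By (\ref{jac curv}), $dy_l/dy_j=F_{j\bar l}/F_{j\bar j}$, and $d/dy_j=F_{j\bar j}^{-1}v_j$ on functions on $\Sigma$. So every derivative $d^py_l/dy_j^p$ with $p\geq1$ is a fixed rational expression in elements of $\mathfrak h$, whose denominator is a power of $F_{j\bar j}$.

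Suppose that $\mathfrak h$ does not separate two points $x,x'\in\Sigma$. Then the germs of $\Sigma$ at $x$ and $x'$ are translates of each other, so $\Sigma$ is invariant under translation by $x'-x$. The theta divisor is a sum of copies of $\Sigma$, so it is invariant too. As the polarization is principal, $x=x'$.

Suppose next that a nonzero tangent vector at $x$ annihilates $\mathfrak h$. Then all $d^py_l/dy_j^p$ with $p\geq2$ vanish at $x$, so the forms $dy_l$ are proportional on $\Sigma$. This is impossible in genus at least $2$. We have proved Statement 1.

Statement 1 implies Statement 2 by Theorem \ref{main}(a).

Finally, assume Statement 2. The class $\kappa$ is positive on the fibers of $Y$, so let $Z\subset Y$ be an irreducible curve of degree $d>0$ over $M$. The map $Z\times_MB\to B$ is finite and flat. For large $k$, the direct image $G_k$ of the restriction of $L^k$ to $Z\times_MB$ is a quotient bundle of $E_k$ of rank $d$. Its determinant is the $k$-th power of the norm of $L$, times a fixed line bundle. Since $\eta$ has trace zero on $Z\times_MB$,
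$$\mu(G_k)=k\,\frac{[\Omega]\cdot Z}{[\omega_M]\cdot Z}+O(1).$$
By (\ref{Kexp}), $\mu(E_k)=ck+O(1)$. Therefore
$$k\,\frac{\kappa\cdot Z}{[\omega_M]\cdot Z}+O(1)=\mu(G_k)-\mu(E_k)\geq\Big(1-\frac d{N_k}\Big)\gap(E_k)\to\infty ,$$
and so $\kappa\cdot Z>0$.
\end{proof}

\end{document}
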